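# Better Roundings for Weighted Completion Time, With and Without Uniform Smith Ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimization of total weighted completion time on unrelated machines. For instances in which every job's weight equals its processing time, Kalaitzis, Svensson and Tarnawski obtained the ratio $\frac{1+\sqrt2}{2}+\varepsilon\approx1.2071$ and showed that their algorithm does no better. We improve the ratio to $6/5+\varepsilon$. We also show that their hypothesis on the weights can be dropped at a small loss: we give a $(1.223+\varepsilon)$-approximation for the general problem, where the best previous ratio was $1.3168+\varepsilon$. Both algorithms round the Configuration-LP, and both analyses can be checked by hand.

## 1 Introduction

An instance of $R||\sum w_jC_j$ consists of machines $\mathcal M$ and jobs $\mathcal J$. Job $j$ has weight $w_j\ge0$ and takes time $p_{ij}\in[0,\infty]$ on machine $i$. We seek a nonpreemptive schedule that minimizes $\sum_jw_jC_j$, where $C_j$ is the time at which $j$ finishes. Smith's rule [Smi56] gives the best order on each machine, so the difficulty lies in assigning the jobs.

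Independent rounding yields the ratio $3/2$ [Sku01, SS99]. Bansal, Srinivasan and Svensson [BSS16] were the first to improve on it, and later work reached $1.45$ [IL23], $1.4$ [Har24] and $1.36+\varepsilon$ [Li25]. The best ratio known to us is $1.3168+\varepsilon$. It is due to Tong and Xu [TX26], who gave a sharper computer-assisted analysis of Li's algorithm.

Kalaitzis, Svensson and Tarnawski [KST17] introduced the special case $R||\sum p_jC_j$ of *uniform Smith ratios*, in which $w_j=p_j$ and $p_{ij}\in\{p_j,\infty\}$. They proved that Shmoys–Tardos rounding [ST93] of the Configuration-LP has ratio exactly $\frac{1+\sqrt2}{2}$ there. Feng, Hu and Li [FHL26] recovered this constant from a compact relaxation. To our knowledge it has not been improved.

### 1.1 Our results

Our algorithms are randomized. The bounds on cost and running time hold in expectation.

**Theorem 1.1.** *For every $\varepsilon>0$, there is a polynomial-time $(6/5+\varepsilon)$-approximation algorithm for $R||\sum p_jC_j$. The integrality gap of its Configuration-LP is at most $6/5$.*

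**Theorem 1.2.** *For every $\varepsilon>0$, there is a polynomial-time $(1.223+\varepsilon)$-approximation algorithm for $R||\sum w_jC_j$. The integrality gap of its Configuration-LP is at most $1.223$.*

In the tight example of [KST17], a machine gets the same load of small jobs whether or not it gets a large job. For Theorem 1.1 we round the large jobs first, and then move fractions of small jobs away from the machines that received more than expected. Optimality of the LP solution supplies a notion of "small" that works on all machines at once. In a similar spirit, Kalaitzis [Kal16] used the distinction between large and small items to beat Shmoys–Tardos rounding for budgeted allocation.

For Theorem 1.2 we must control the variance of every prefix of every machine's job order. The algorithms of [Li25, TX26] split the jobs into geometric classes and round the classes independently. We instead round all jobs together, by pushing flow around random even subgraphs of an auxiliary network. In each step, a prefix with at least two fractional jobs is only half as likely to change as a single fractional job. A piecewise cubic potential turns this into a variance bound.

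### 1.2 Lower bounds and limitations

Both problems are APX-hard, and both integrality gaps are at least $13/12$ (see [KST17]). We do not determine either gap. Theorem 1.2 also falls about $0.016$ short of extending the constant $\frac{1+\sqrt2}{2}$ to all instances. Our proofs need machine-independent weights, so they do not cover the variant with weights $w_{ij}$ mentioned in [KST17]. We make no claim about the makespan.

### 1.3 Outline

Section 2 introduces the LP and reduces both theorems to variance bounds. Section 3 describes the algorithms. Sections 4 and 5 prove Theorems 1.1 and 1.2.

## 2 The Configuration-LP

Jobs of weight zero can be run last, so assume $w_j>0$. Let $\mathcal J_i=\{j:p_{ij}<\infty\}$, and let $\mathrm{cost}_i(C)$ be the optimal cost of a configuration $C\subseteq\mathcal J_i$ on machine $i$. The empty configuration is allowed. The relaxation is

$$\min\sum_{i,C}y_{iC}\,\mathrm{cost}_i(C)\quad\text{s.t.}\quad\sum_Cy_{iC}=1\ \ \forall i,\qquad\sum_i\sum_{C\ni j}y_{iC}=1\ \ \forall j,\qquad y\ge0 .$$

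A feasible solution within a factor $1+\varepsilon$ of the optimum can be found in polynomial time [SW13]. We write $x_{ij}=\sum_{C\ni j}y_{iC}$ for its marginals. Throughout, $t_+=\max(t,0)$, and $\bar x=\min(x,1-x)$ for $x\in[0,1]$.

### 2.1 Reduction to variances

Following Li [Li25], we let the weights play the role of sizes. Put $\sigma_{ij}=p_{ij}/w_j$ and order $\mathcal J_i$ by nonincreasing $\sigma_{ij}$. A *prefix* of machine $i$ is an initial segment of this order.

Under Smith's rule, job $j$ contributes $\sigma_{ij}w_j^2$ to the cost, and a pair $\{j,j'\}$ contributes $\min(\sigma_{ij},\sigma_{ij'})w_jw_{j'}$. With the prefixes $S_t=\{j\in\mathcal J_i:\sigma_{ij}>t\}$, this gives

$$\mathrm{cost}_i(C)=\frac12\int_0^\infty\Big(w(C\cap S_t)^2+\sum_{j\in C\cap S_t}w_j^2\Big)\,dt.\tag{1}$$

Fix a prefix $S$ of machine $i$. Draw $C$ with probability $y_{iC}$ and put

$$L=w(C\cap S),\qquad\mu=\mathbb E L,\qquad Q=\sum_{j\in S}x_{ij}w_j^2 .$$

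Consider a rounding that preserves the marginals, and let $\hat L$ be the total weight of the jobs of $S$ that it assigns to $i$. The integrand of (1) has expectation $\mathbb EL^2+Q$ under the LP and $\mu^2+\operatorname{Var}\hat L+Q$ under the rounding. The latter is at most $\alpha$ times the former exactly when

$$\operatorname{Var}\hat L\ \le\ \mathrm{Bud}_\alpha:=\alpha\,\mathbb E(L-\mu/\alpha)^2+(1-1/\alpha)\mu^2+(\alpha-1)Q.\tag{2}$$

### 2.2 Major and minor jobs

This subsection concerns $R||\sum p_jC_j$. Here only the prefix $S=\mathcal J_i$ matters, and we write $\mu_i$ and $\hat L_i$ for its quantities.

We may assume that $y$ is exactly optimal. To see this, round all sizes up to multiples of $\varepsilon p_{\max}/|\mathcal J|$. Twice the cost of an assignment is the squared Euclidean norm of the vector of all machine loads and all job sizes. This vector has norm at least $p_{\max}$ and moves by at most $2\varepsilon p_{\max}$. So every cost changes by a factor in $[1,(1+2\varepsilon)^2]$.

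After scaling, the sizes are polynomially bounded integers. The dual separation problem is then solved exactly by dynamic programming over the total size of a configuration. The ellipsoid method yields an optimal $y$ with polynomial support.

Call job $j$ *minor* if $p(C)\ge5p_j$ for some configuration $C\ni j$ in the support of $y$, and *major* otherwise.

**Lemma 2.1.** *Every configuration in the support has at most four major jobs. Every minor job $j\in\mathcal J_i$ satisfies $p_j(4-3x_{ij})\le\mu_i$.*

*Proof.* The smallest of any five jobs in a support configuration is minor, which proves the first claim.

Let $C$ witness that $j$ is minor, and let $C'\not\ni j$ be in the support on machine $i$. Moving $j$ from a small mass of $C$ to an equal mass of $C'$ changes the objective at rate $p_j\,(p(C')+p_j-p(C))$. By optimality, $p(C')\ge4p_j$. Hence $\mu_i\ge x_{ij}p_j+4(1-x_{ij})p_j$. ∎

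## 3 The Rounding Algorithms

Both algorithms modify $x$ gradually. A pair $(i,j)$ is *live* if currently $0<x_{ij}<1$, and its *volume* is $v_{ij}=w_jx_{ij}$. A job that belongs to a live pair belongs to at least two.

### 3.1 Uniform Smith ratios

Our subroutine, *path rounding*, is the dependent rounding of [GKPS06] applied to volumes. Given a set of jobs, consider the bipartite graph of their live pairs. Choose a cycle, or a maximal path if there is no cycle. Add $\delta$ and $-\delta$ alternately to the volumes along it. Here $\delta$ takes its largest or its smallest feasible value, with probabilities that make $\mathbb E\delta=0$. Each step removes a live pair, and we repeat until none is left.

Suppose that at some time machine $i$ has exactly one live pair $(i,j)$. We call $j$ the *last job* of $i$. Let $q_i=p_j$, let $t_i$ be the value of $x_{ij}$ at the first such time, and let $\zeta_i$ be the final value of $x_{ij}$ minus $t_i$. If there is no such time, put $q_i=t_i=\zeta_i=0$.

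**Fact 3.1.** *Path rounding assigns every job and preserves the marginals. Moreover:*

1. *The load of $i$ changes by $q_i\zeta_i$ in total, and $\mathbb E[\zeta_i^2\mid q_i,t_i]=t_i(1-t_i)$.*
2. *Let $i\ne i'$, and let $\varphi_i,\varphi_{i'}$ be nonnegative functions of $(q_i,t_i)$ and $(q_{i'},t_{i'})$ respectively. Then $\mathbb E[\varphi_i\zeta_i\,\varphi_{i'}\zeta_{i'}]\le0$.*
3. *Let $f_j\ge0$ be concave functions on $[0,1]$. Then $\mathbb E f_{\rm last}(t_i)\le\sum_jf_j(x_{ij})$. Here $x$ is the input, and $f_{\rm last}$ is the function of the last job of $i$, or zero if there is none.*

*Proof.* Each $x_{ij}$ is a martingale. A chosen path ends at two machines with one live pair each, and it moves their loads in opposite directions. All other loads and all job totals are unchanged. This gives the first sentence and (1).

For (2), consider the process that is zero until $i$ acquires its last job $j$ and equals $\varphi_i(x_{ij}-t_i)$ afterwards. It is a martingale that ends at $\varphi_i\zeta_i$. The increments of two such processes have nonpositive product, so the product of the processes is a supermartingale.

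For (3), stop when $i$ acquires its last job or the rounding ends. At that time $f_{\rm last}(t_i)\le\sum_jf_j(x_{ij})$, and the right side is a supermartingale. ∎

We also need a rule for moving a minor job $j$ between machines. Partition a circle of circumference one into arcs of lengths $x_{ij}$, $i\in\mathcal M$. For $i\ne i'$, let $\tau^j_{ii'}$ be the measure of the points of arc $i$ whose antipode lies in arc $i'$. Then

$$\tau^j_{ii'}=\tau^j_{i'i},\qquad\sum_{i'\ne i}\tau^j_{ii'}=x_{ij}-(2x_{ij}-1)_+=\bar x_{ij}.$$

Put $\Lambda_i=\sum_{j\text{ minor}}p_j\bar x_{ij}$ and $\lambda_i=\min(\Lambda_i,\mu_i/3)$.

> **Algorithm 1.**
> 1. Apply path rounding to the major jobs, obtaining $q_i,t_i,\zeta_i$.
> 2. Let $B_i=\lambda_i/(2\max(t_i,1-t_i))$ if $q_i\ge\lambda_i$, and $B_i=0$ otherwise. Let $\xi_i=B_i\zeta_i/\Lambda_i$, with $\xi_i=0$ if $\Lambda_i=0$.
> 3. For each minor job $j$, set $x'_{ij}=x_{ij}+\sum_{i'\ne i}\tau^j_{ii'}(\xi_{i'}-\xi_i)$.
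> 4. Apply path rounding to the minor jobs, starting from $x'$.

Since $|\zeta_i|\le\max(t_i,1-t_i)$, we have $|\xi_i|\le1/2$. Hence $x'_{ij}\ge x_{ij}-\bar x_{ij}\ge0$, and $x'_{ij}=0$ whenever $x_{ij}=0$. Symmetry of $\tau^j$ gives $\sum_ix'_{ij}=1$. Finally $\mathbb E\xi_i=0$, so Algorithm 1 preserves all marginals.

### 3.2 Arbitrary Smith ratios

From the current $x$ we build a multigraph, the *network*. It has a root, and a vertex for each job that belongs to a live pair. Let $j_1,\dots,j_n$ be the jobs that are live on machine $i$, in the order of Section 2.1.

- If $n=1$, join $j_1$ to the root.
- If $n\ge2$, add a path $u_{i,2},\dots,u_{i,n},\text{root}$ through new vertices. Join $j_1$ to $u_{i,2}$, and join $j_k$ to $u_{i,k}$ for each $k\ge2$.

The edges at jobs are *job edges*, and they correspond to the live pairs. The path edge that leaves $u_{i,k}$ toward the root is the *segment* $(i,k)$.

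An edge set is *even* if every vertex has even degree in it. Edmonds and Johnson [EJ73] (see also [Sch03, Ch. 29]) showed that the convex hull of the even edge sets consists of the vectors $z\in[0,1]^E$ with

$$z(O)-z(D\setminus O)\le|O|-1\quad\text{for every cut }D\text{ and every }O\subseteq D\text{ of odd size}.\tag{3}$$

Linear optimization over this polytope takes polynomial time. So does writing a rational point of it as a convex combination of vertices [GLS93, Thm. 6.5.11].

The next lemma is a variant of the familiar fact that the constant vector $2/3$ lies in this polytope when the graph is bridgeless.

**Lemma 3.2.** *One can efficiently sample an even edge set of the network that contains each job edge with probability $2/3$ and each segment with probability $1/3$.*

*Proof.* Let $z$ be the vector of these probabilities. If $|O|\ge3$, then $z(O)\le\frac23|O|\le|O|-1$. For $|O|=1$, inequality (3) holds whenever the cut contains two job edges or two segments. We show that every cut does. Let $U\neq\emptyset$ be the side without the root.

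- If $U$ contains only jobs, each of them contributes two job edges.
- If $U$ meets the paths of two machines, each path contributes a segment.
- If $U$ meets only the path of machine $i$ and $u_{i,2}\notin U$, this path enters and leaves $U$. It contributes two segments.
- If $U$ meets only the path of machine $i$ and $u_{i,2}\in U$, consider the two jobs adjacent to $u_{i,2}$. If such a job lies outside $U$, its edge to $u_{i,2}$ is cut. If it lies in $U$, its edge for another machine is cut. This gives two job edges. ∎

> **Algorithm 2.** While there is a live pair:
> 1. Build the network and sample an even set $K$ as in Lemma 3.2.
> 2. Orient $K$ so that in-degree equals out-degree at every vertex. Reverse the whole orientation with probability $1/2$.
> 3. Let $\delta$ be the smallest volume of a live pair. For each job edge $(i,j)\in K$, add $\delta$ to $v_{ij}$ if the edge points away from $j$, and subtract $\delta$ otherwise.

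**Fact 3.3.** *Each step keeps $x$ a fractional assignment. Given the current state:*

1. *Each live volume changes by $+\delta$ or $-\delta$ with probability $1/3$ each, and is otherwise unchanged.*
2. *The total volume of a prefix with at least two live jobs changes by $+\delta$ or $-\delta$ with probability $1/6$ each, and is otherwise unchanged.*

*Proof.* Volumes stay nonnegative by the choice of $\delta$, and flow conservation at $j$ preserves $\sum_iv_{ij}=w_j$. Part (1) follows from Lemma 3.2.

If a prefix of machine $i$ has $k\ge2$ live jobs, they are $j_1,\dots,j_k$. By flow conservation at $u_{i,2},\dots,u_{i,k}$, their total volume changes by $\delta$ times the signed flow on segment $(i,k)$. This proves (2). ∎

In each step, the smallest live volume drops to zero with probability $1/3$. So the expected number of steps is at most $3|\mathcal M||\mathcal J|$. All volumes remain integer combinations of the initial ones, so their bit lengths stay polynomial. Each volume is a bounded martingale, so the marginals are preserved.

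## 4 Analysis for Uniform Smith Ratios

Step 3 of Algorithm 1 lowers the variance on one machine but adds variance to others. We first charge the added variance to the machine that causes it. We then compare each machine's total charge with its budget (2).

Let $q'_i,t'_i$ describe the last job of $i$ in step 4, and define

$$V_i=\mathbb E\big[t_i(1-t_i)\big((q_i-B_i)^2+B_i^2\big)\big],\qquad V'_i=\mathbb E\big[t'_i(1-t'_i)\,q_i'^{\,2}\big].$$

**Lemma 4.1.** $\sum_i\operatorname{Var}\hat L_i\le\sum_i(V_i+V'_i)$.

*Proof.* Condition on step 1. By Fact 3.1(1), the conditional variance of $\hat L_i$ has expectation $V'_i$. The conditional mean of $\hat L_i-\mu_i$ is

$$(q_i-B_i)\zeta_i+\sum_{i'\ne i}\pi_{ii'}B_{i'}\zeta_{i'},\qquad\pi_{ii'}=\frac1{\Lambda_{i'}}\sum_{j\text{ minor}}p_j\tau^j_{ii'},$$

where $\pi_{ii'}=0$ if $\Lambda_{i'}=0$. All coefficients are nonnegative, since $0\le B_i\le q_i$. When we square this expression, the cross terms therefore have nonpositive expectation by Fact 3.1(2). Now sum over $i$ and use $\sum_{i\ne i'}\pi_{ii'}^2\le\big(\sum_{i\ne i'}\pi_{ii'}\big)^2\le1$. ∎

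It remains to prove the following statement about a single machine.

**Theorem 4.2.** *On every machine, $V_i+V'_i\le\mathrm{Bud}_{6/5}$.*

Fix the machine and drop the index $i$. The case $\mu=0$ is trivial, so scale the sizes to make $\mu=1$. Then $\lambda=\min(\Lambda,1/3)$. Split $Q=Q_{\rm maj}+Q_{\rm min}$ according to the job types. From now on $x_j$ denotes the LP marginal.

### 4.1 The Major Jobs

**Lemma 4.3.** *For every $a\ge2/3$,*
$$V\le\tfrac14\big(a-\lambda+\lambda^2/a\big)^2+\sum_{j\text{ major}}x_jp_j(p_j-a)_+ .$$

*Proof.* Apply Fact 3.1(3) with $f_j(x)=xp_j(p_j-a)_+$. It then suffices to show that, in every outcome,

$$t(1-t)\big((q-B)^2+B^2\big)-tq(q-a)_+\le\tfrac14\big(a-\lambda+\lambda^2/a\big)^2 .$$

If $q<\lambda$ or $q=0$, the left side is at most $\lambda^2/4\le(a-\lambda)^2/4$.

Otherwise put $z=\bar tq$. We have $2t(1-t)B=\bar t\lambda$ and $B\le\lambda$. So the first term on the left is at most $z(q-z)-z(\lambda-\lambda^2/q)$. Since $tq\ge z$, the left side is at most

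$$z\big(\min(q,a)+\lambda^2/q-\lambda-z\big).$$

Over $q\ge\lambda$, the function $\min(q,a)+\lambda^2/q$ is largest at $q=a$. Maximizing over $z$ finishes the proof. ∎

### 4.2 The Minor Jobs

**Lemma 4.4.** $V'\le Q_{\rm min}/5+\min(\lambda/5,\,1/36)$.

*Proof.* Since $\mathbb Ex'=x$, Jensen's inequality lets us use Fact 3.1(3) with the LP marginals. Also $\min(\lambda/5,1/36)=\min(\Lambda/5,1/36)$, and we prove these two bounds in turn. By Lemma 2.1, a minor job with size $p$ and marginal $x$ has $p\le1/(4-3x)$.

First, $V'\le\sum_{j\text{ minor}}p_j^2x_j(1-x_j)$. To get $V'\le Q_{\rm min}/5+\Lambda/5$, we need $px(\frac45-x)\le\bar x/5$ for each job. This is trivial for $x\ge4/5$. Otherwise it follows from $x(4-5x)\le\bar x(4-3x)$. That inequality is clear for $x\le1/2$. For $x>1/2$ it reads $8x^2-11x+4\ge0$, and this quadratic has negative discriminant.

Second, $z(p-z)\le\frac1{36}+z(p-\frac13)_+$ for all $z\ge0$. Hence

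$$V'\le\tfrac1{36}+\sum_{j\text{ minor}}\bar x_jp_j\big(p_j-\tfrac13\big)_+ ,$$

and we need $\bar x(p-\frac13)\le xp/5$ for each job. For $x\le1/2$ this follows from $p\le2/5$. For $x>1/2$ it reads $p(1-1.2x)\le(1-x)/3$, which is trivial if $x\ge5/6$. In the remaining case, the bound on $p$ reduces it to $3x^2-3.4x+1\ge0$. This quadratic also has negative discriminant. ∎

### 4.3 The Cost of the LP

A minor job whose marginal is close to one can hardly move in step 3. However, the LP cannot keep such a job apart from the large jobs either. To account for this, put

$$H=\{j\text{ minor}:x_j>3/4\},\qquad h=p(H),\qquad a=0.875-0.08h .$$

Since $\mu=1$, we have $h\le4/3$, and so $a>0.768$.

**Lemma 4.5.**
$$\tfrac65\,\mathbb E\big(L-\tfrac56\big)^2+\tfrac15Q_{\rm maj}\ \ge\sum_{j\text{ major}}x_jp_j(p_j-a)_++0.0255-0.09\lambda-0.03h .$$

*Proof.* Let $\psi(p)=0.2p^2-0.03p-p(p-a)_+$. We claim that every support configuration $C$, with load $L$, satisfies

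$$\tfrac65\big(L-\tfrac56\big)^2+\sum_{j\in C\text{ major}}\psi(p_j)+0.12\,p(H\setminus C)+0.0045\ \ge\ 0.\tag{4}$$

Let $Z$ be the total size of the major jobs in $C$ that are larger than $a$. Let $Y$ be the total size of the other major jobs in $C$.

*Case $Z<\frac56+0.05$.* A major job of size $p>a$ has $p\le Z$, so $\psi(p)=p(a-0.03-0.8p)\ge0$. Any other major job has $\psi(p)=0.2p^2-0.03p\ge-0.001125$. There are at most four major jobs, so (4) holds.

*Case $Z\ge\frac56+0.05$.* Here

$$\tfrac65\big(L-\tfrac56\big)^2\ge\tfrac65\big(Z-\tfrac56\big)^2+0.12(L-Z),\qquad L-Z\ge Y+h-p(H\setminus C).$$

Also $\sum\psi(p_j)\ge-0.8Z^2+(a-0.03)Z-0.03Y$. So the left side of (4) is at least

$$0.4Z^2-(1.155+0.08h)Z+0.8378+0.12h .$$

The discriminant is $0.0064h^2-0.0072h-0.006455$, which is negative on $[0,4/3]$. This proves (4).

Now take expectations in (4), using $\sum_{j\text{ major}}x_jp_j=1-\sum_{j\text{ minor}}x_jp_j$. The lemma follows once we show that

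$$0.03\sum_{j\text{ minor}}x_jp_j+0.12\sum_{j\in H}(1-x_j)p_j-0.03h\le0.09\lambda .$$

A minor job outside $H$ contributes $0.03x_jp_j$ to the left side, and a job in $H$ contributes $0.09(1-x_j)p_j$. In both cases the contribution is at most $0.09\bar x_jp_j$ and at most $0.03x_jp_j$. So the left side is at most $\min(0.09\Lambda,0.03)=0.09\lambda$. ∎

*Proof of Theorem 4.2.* By (2) and Lemmas 4.3–4.5, $V+V'-\mathrm{Bud}_{6/5}\le\Psi(\lambda,h)-\frac16-0.0255$, where

$$\Psi(\lambda,h)=\tfrac14\big(a-\lambda+\lambda^2/a\big)^2+\min\big(\tfrac\lambda5,\tfrac1{36}\big)+0.09\lambda+0.03h .$$

The function $a-\lambda+\lambda^2/a$ is positive and jointly convex, and $a$ is affine in $h$. Thus $\Psi$ is convex on each of the rectangles $[0,\frac5{36}]\times[0,\frac43]$ and $[\frac5{36},\frac13]\times[0,\frac43]$. Its values at their corners, rounded up, are:

| | $\lambda=0$ | $\lambda=5/36$ | $\lambda=1/3$ |
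|---|---|---|---|
| $h=0$ | 0.192 | 0.184 | 0.170 |
| $h=4/3$ | 0.188 | 0.188 | 0.182 |

All are smaller than $\frac16+0.0255=0.19216\ldots$ ∎

By Lemma 4.1 and Theorem 4.2, inequality (2) holds with $\alpha=6/5$ after summing over the machines. So the expected cost of Algorithm 1 is at most $6/5$ times the LP optimum. This holds for arbitrary sizes, since the rounding in Section 2.2 serves only to compute $y$. Theorem 1.1 follows.

## 5 Analysis for Arbitrary Smith Ratios

Let $\alpha=1.223$. By (1), Theorem 1.2 is a consequence of the next statement.

**Theorem 5.1.** *For every feasible $y$, Algorithm 2 satisfies $\operatorname{Var}\hat L\le\mathrm{Bud}_\alpha$ on every prefix of every machine.*

Fix the machine and the prefix $S$, and drop the machine index. The case $\mu=0$ is trivial. The algorithm is invariant under scaling of the weights, so assume $\mu=\alpha$.

We construct a potential that ends at $\hat L^2$ and does not increase in expectation. It has a convex term in the total live volume and concave terms in the individual live volumes. By Fact 3.3 the individual volumes move twice as often as the total, which lets the concave terms pay for the convex one.

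### 5.1 Auxiliary Functions

Let $b=0.776$, $A=0.452\,b^2$ and $u(t)=\min(t/b,1)$. For $t\ge0$ define

$$G(t)=\begin{cases}t^3/(6b),&t\le b,\\ t^2/2-bt/2+b^2/6,&t\ge b,\end{cases}\qquad F(t)=A-\frac{(b-t)_+^3}{3b},$$

$$g(t)=\max\big(t^2-0.97t,\ G(t)\big).$$

Both $F$ and $G$ are twice continuously differentiable, with $G''=u$ and $F''=2u-2$. The function $F$ is nondecreasing, and $0\le F\le A$. For $t\ge\delta>0$, write $\Delta_\delta(t)=G(t+\delta)+G(t-\delta)-2G(t)$.

**Lemma 5.2.**

1. *$F(t)+t^2-G(t)\ge0.97t$ for all $t\ge0$.*
2. *$A\le\alpha(\alpha-1)$, and $g(t)\le(\alpha-1)t^2+\alpha(t-1)_+^2$ for all $t\ge0$.*
3. *$\Delta_\delta(t+t')\le\Delta_\delta(t)+\Delta_\delta(t')$ for all $t,t'\ge\delta$.*

*Proof.* (1) The difference of the two sides is convex, since its second derivative is $u$. As $0.97=5b/4$, on $[0,b]$ it equals $A-b^2/3-bt/4+t^3/(6b)$. Its minimum is therefore attained at $t=b/\sqrt2$, and it equals $\big(0.452-\frac13-\frac1{6\sqrt2}\big)b^2>0$.

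(2) We have $A<0.2722<\alpha(\alpha-1)$. Let $r(t)=0.223t^2+1.223(t-1)_+^2$.

For $t\le1$, clearly $t^2-0.97t\le r(t)$. For $t\ge1$, the difference $r(t)-(t^2-0.97t)$ is $0.446t^2-1.476t+1.223$, which has negative discriminant.

For $t\le b$, we have $G(t)\le t^2/6\le r(t)$. For $t\ge b$,

$$r(t)-G(t)\ge-0.277t^2+0.388t-0.101+1.223(t-1)_+^2 .$$

On $[b,1]$ the right side is concave, and it is positive at both ends. At $t=1+s$ with $s\ge0$ it equals $0.946s^2-0.166s+0.01$, which has negative discriminant.

(3) We have $\Delta_\delta(t)=\int_0^\delta(\delta-s)\,u_s(t)\,ds$, where $u_s(t)=u(t+s)+u(t-s)$. So it suffices to prove $u_s(t+t')\le u_s(t)+u_s(t')$. If $t+s\ge b$ and $t'+s\ge b$, the right side is at least $2$ and the left side is at most $2$. Otherwise, say $t+s<b$. Then $u_s(t)=2t/b$, and the inequality holds because $u_s$ is $(2/b)$-Lipschitz. ∎

### 5.2 The Potential

Let $(v_j)_{j\in S}$ be the current volumes, let $T=\sum_{j\in S}v_j$, and let $I\subseteq S$ be the set of live jobs. For $N\subseteq S$ put

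$$\Gamma_N=F\Big(\sum_{j\in N}v_j\Big)+\sum_{j\in N}\Big(\frac{g(w_j)}{w_j}\,v_j-G(v_j)\Big).$$

The potential is

$$\Phi=\begin{cases}T^2+\Gamma_I,&|I|\ge2,\\ T^2+\sum_{j\in I}v_j(w_j-v_j),&|I|\le1.\end{cases}$$

**Lemma 5.3.** *In every state, $\Phi\le T^2+\Gamma_N$ whenever $I\subseteq N\subseteq S$.*

*Proof.* A job in $N\setminus I$ has $v_j\in\{0,w_j\}$. Its term in $\Gamma_N$ is nonnegative, because $g\ge G$. Since $F$ is nondecreasing, $\Gamma_I\le\Gamma_N$. This settles the case $|I|\ge2$. If $I=\emptyset$, then $\Gamma_I=F(0)\ge0$. If $I=\{j\}$, then Lemma 5.2(1) gives

$$\Gamma_I\ge F(v_j)+(w_j-0.97)v_j-G(v_j)\ge v_j(w_j-v_j).\qquad∎$$

**Lemma 5.4.** *Under Algorithm 2, $\Phi$ is a supermartingale.*

*Proof.* Consider one step, and let $I$ be the live set before it. If $I=\emptyset$, nothing changes. If $I=\{j\}$, then $\Phi=T^2+v_j(w_j-v_j)$ both before and after the step. This is an affine function of $v_j$, so its expectation is unchanged.

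Suppose that $|I|\ge2$. By Lemma 5.3, it suffices to bound the expected change of $T^2+\Gamma_I$ with $I$ held fixed. Let $R=\sum_{j\in I}v_j$. The difference $T-R$ does not change, and $F''+2=2G''$. Hence $T^2+F(R)$ equals $2G(R)$ plus an affine function of $R$. Affine terms have expected change zero. By Fact 3.3, the expected change is therefore

$$\frac16\cdot2\Delta_\delta(R)-\frac13\sum_{j\in I}\Delta_\delta(v_j).$$

Every live volume is at least $\delta$, so this is nonpositive by Lemma 5.2(3). ∎

*Proof of Theorem 5.1.* The potential is bounded, and it equals $\hat L^2$ at the end. At the start, Lemma 5.3 with $N=S$ gives $\Phi\le\mu^2+A+\sum_{j\in S}x_jg(w_j)$. By Lemmas 5.4 and 5.2(2),

$$\operatorname{Var}\hat L\le\alpha(\alpha-1)+(\alpha-1)Q+\alpha\sum_{j\in S}x_j(w_j-1)_+^2 .$$

We finish with a bound on the LP that is also used in [TX26]. The function $(t-1)_+^2$ is convex and vanishes at zero, so it is superadditive. Thus $(L-1)^2\ge\sum_{j\in C\cap S}(w_j-1)_+^2$ for every configuration $C$, and

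$$\operatorname{Var}\hat L\le\alpha\,\mathbb E(L-1)^2+\alpha(\alpha-1)+(\alpha-1)Q .$$

Since $\mu=\alpha$, the right side is $\mathrm{Bud}_\alpha$. ∎

Applying Algorithm 2 to a near-optimal LP solution gives the approximation ratio in Theorem 1.2. Applying it to an optimal one gives the bound on the integrality gap.
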